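\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\pr}{\noindent{\it Proof.} \ }
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hn}{\mathcal{H}_{n}}
\newcommand{\Pd}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}
\title{Almost all zeros in the hyperelliptic ensemble are simple}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The random matrix model of Katz and Sarnak predicts that almost all zeros of the zeta functions of hyperelliptic curves over a fixed finite field are simple when the genus $g$ is large. In 2018, Bui and Florea showed by pair correlation that at least $67.25\%$ of them are. We prove the prediction for every finite field of odd order. In fact, of the $2g$ zeros only $O(\log^{3} g)$ are multiple on average. The same bound holds for power residue symbols of any prime power order.
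\end{abstract}

\section{Introduction}

\footnotetext{2020 Mathematics Subject Classification. Primary 11M38; Secondary 11G20.}

Let $q$ be an odd prime power and let $\Hn$ be the set of monic squarefree polynomials of degree $n$ in $\F_{q}[t]$. We study the multiplicities of the zeros of
\[
   L(u,\chi_{D}) = \sum_{f \ \mathrm{monic}} \chi_{D}(f) u^{\deg f}
\]
where $D \in \Hn$ and $\chi_{D}(f) = (\frac{f}{D})$ is the Jacobi symbol. This is a polynomial of degree $n-1$. Apart from a possible substitution $u \mapsto -u$, and a factor $1-u$ when $n$ is even, it is the numerator of the zeta function of the curve $y^{2}=D(t)$ of genus $g = \lfloor \frac{n-1}{2} \rfloor$ (see \cite{Ro}). By Weil's theorem its $2g$ non-trivial zeros lie on the circle $|u|=q^{-1/2}$. Much less is known about whether they are distinct. Let $\M(D)$ be the number of zeros of $L(u,\chi_{D})$ which are not simple, counted with multiplicity.

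When $g$ is fixed and $q \to \infty$, Chavdarov \cite{Ch} and Kowalski \cite{Ko} showed that the numerator is almost always irreducible, so that $\M(D)=0$. Katz and Sarnak \cite{KS} proved that the spacings of the zeros follow random matrix theory if first $q \to \infty$ and then $g \to \infty$. The limit which corresponds to the classical problems over $\mathbb{Q}$ is the one in which $q$ stays fixed. The same statistics are expected there, and they would imply the following. \\

\noindent{\bf Simple Zeros Conjecture} \ For each fixed odd $q$,
\begin{equation}
   \frac{1}{|\Hn|} \sum_{D \in \Hn} \M(D) = o(n) \qquad (n \to \infty) .
   \label{eq:conj}
\end{equation}

Multiple zeros do occur. Li \cite{Li} found infinitely many of these curves whose zeta function vanishes at the central point, and such a zero has even order. The best result known to us towards (\ref{eq:conj}) for an arbitrary fixed $q$ is due to Bui and Florea \cite{BF}. Adapting Montgomery's pair correlation method \cite{Mo}, they proved for odd $n$ that the proportion of simple zeros is at least $0.6725\ldots + o(1)$. Alp\"oge and Furman \cite{AF} recently obtained this constant unconditionally for the Riemann zeta function.

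We prove (\ref{eq:conj}) with a power of $\log n$ in place of $o(n)$. The argument is the same for characters of higher order, so we include them. Let $\ell$ be a prime, let $q$ now be any prime power with $q \equiv 1 \pmod{\ell}$, and fix a non-trivial character $\psi$ of $\F_{q}^{\times}$ whose order is a power of $\ell$. Put $\psi(0)=0$ and
\begin{equation}
   \chi_{D}(f) = \psi \Big( \prod_{D(\alpha)=0} f(\alpha) \Big) .
   \label{eq:chi}
\end{equation}
This is a primitive Dirichlet character modulo $D$, and it is the Jacobi symbol when $\psi$ has order two. Define $L(u,\chi_{D})$ and $\M(D)$ as before.

\begin{theorem}
For $n \ge 2$ we have
\begin{equation}
   \frac{1}{|\Hn|} \sum_{D \in \Hn} \M(D) \ll \log^{3} n .
   \label{eq:main}
\end{equation}
Moreover, for $X \ge 2$ the proportion of $D \in \Hn$ with $\M(D) > X$ is
\begin{equation}
   \ll \frac{(\log n)^{2} \log X}{X} .
   \label{eq:tail}
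\end{equation}
The implied constants depend only on $\ell$. In particular, (\ref{eq:conj}) holds for every odd $q$.
\end{theorem}

Thus for almost every curve all but $(\log g)^{2+\epsilon}$ of the zeros are simple. By a theorem of Tate \cite{Ta}, the rank of the ring of $\F_{q}$-endomorphisms of the Jacobian is the sum of the squares of the multiplicities of the distinct non-trivial zeros. This rank therefore lies between $2g$ and $2g+\M(D)^{2}$, and it equals $2g+O((\log g)^{4+\epsilon})$ for almost all $D$. One expects that $\M(D)=0$ for almost all $D$. We do not prove this stronger statement.

There is a similar result for the set $\Pd_{n}$ of monic irreducible polynomials of degree $n$.

\begin{theorem}
Let $A(n) = |\Pd_{n}|^{-1} \sum_{P \in \Pd_{n}} \M(P)$. For every $\epsilon>0$ we have
\[
   A(n) \ll_{\ell,\epsilon} n^{\frac{1}{2}+\epsilon}
   \qquad \mbox{and} \qquad
   \frac{1}{N} \sum_{n \le N} A(n) \ll_{\ell} 1 .
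\]
\end{theorem}

Our proofs separate the zeros $\ell$-adically. In the quadratic case they use $L(u,\chi_{D})$ modulo $4$. Its reduction modulo $2$ is classical and depends only on the degrees of the prime factors of $D$; it expresses the action of Frobenius on the $2$-torsion of the Jacobian (see \cite{Co}). Congruences have been used before to control zeros, notably by Ellenberg, Li and Shusterman \cite{ELS} for non-vanishing at a given point, and Koymans, Pagano and Shusterman have announced a $2$-adic approach to the central point. The next $2$-adic digit involves quadratic characters of differences of roots of $D$, as one would expect from the description of the $4$-torsion field in \cite{Ye}. These characters are analogues of the spin symbols of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}, whose joint distribution was studied by Koymans and Milovic \cite{KM}. The only deep result that our proofs require is Weil's bound for character sums. \\

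\noindent{\bf Notation} \ A prime is a monic irreducible polynomial in $\F_{q}[t]$, and $P,Q,R$ denote primes. We write $d_{P}=\deg P$, and $\sum_{\{P,R\}}$ is a sum over unordered pairs of distinct primes dividing $D$. Let $\omega$ generate the group of values of $\psi$ on $\F_{q}^{\times}$ and put $\lambda=\omega-1$, so that $\mathbb{Z}[\omega]/(\lambda)=\F_{\ell}$. In the quadratic case $\lambda=-2$. If $\psi(x)=\omega^{k}$, let $\ind x \in \F_{\ell}$ be the class of $k$. Then $\ind$ is a homomorphism from $\F_{q}^{\times}$ onto $\F_{\ell}$, and
\begin{equation}
   \psi(x) \equiv 1+\lambda \ind x \pmod{\lambda^{2}} .
   \label{eq:ind}
\end{equation}
Let $P$ have degree $d$, let $\alpha \in \F_{q^{d}}$ be a root of $P$, and let $\mathrm{N}$ be the norm from $\F_{q^{d}}$ to $\F_{q}$. We define
\begin{equation}
   s_{j}(P) = \ind \mathrm{N}(\alpha^{q^{j}}-\alpha) \quad (d \nmid j) , \qquad
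   S_{P}(u) = \sum_{j=1}^{d-1} s_{j}(P) u^{j} \in \F_{\ell}[u] .
   \label{eq:spin}
\end{equation}
These do not depend on the choice of $\alpha$. If $\ell \mid d$ we put
\begin{equation}
   \kappa(P) = \max_{c \in \F_{\ell}} \ \deg \gcd ( S_{P}(u)+c , \ u^{d}-1 ) ,
   \label{eq:kappa}
\end{equation}
and if $\ell \nmid d$ we put $\kappa(P)=0$. For $\ell \nmid m$, let $h(m)$ be the least $h \ge 1$ with $\ell^{h} \equiv \pm 1 \pmod{m}$. As usual $e(x)=e^{2\pi i x}$ and $\phi$ is Euler's function. Implied constants may depend on $\ell$ but never on $q$. Note that $q>\ell$, so $q \ge 3$.

\subsection{Proof of Theorem 1}

Theorem 1 follows quickly from the next statement, which is a consequence of Lemmas 4 and 5. We prove it in Section 2.1.

\begin{corollary}
For every $D \in \Hn$,
\begin{equation}
   \M(D) \le 2 \sum_{P \mid D} \kappa(P) + 3 \sum_{\{P,R\}} \gcd(d_{P},d_{R}) .
   \label{eq:ineq}
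\end{equation}
For every $d \ge 1$,
\begin{equation}
   \frac{1}{|\Pd_{d}|} \sum_{P \in \Pd_{d}} \kappa(P)
   \ll \sum_{m \mid d, \ \ell \nmid m} \phi(m) \ell^{-h(m)/2} .
   \label{eq:mean}
\end{equation}
\end{corollary}

\noindent{\it Proof of Theorem 1.} \ Any $m$ with $h(m)=h$ divides $\ell^{h}-1$ or $\ell^{h}+1$. By the divisor bound there are $\ll \ell^{h/4}$ such $m$, and hence
\begin{equation}
   \sum_{\ell \nmid m} \ell^{-h(m)/2} \ll 1 .
   \label{eq:conv}
\end{equation}
Since $|\Hn|=q^{n}-q^{n-1}$, a given monic polynomial $f$ divides a proportion at most $\frac{3}{2} q^{-\deg f}$ of the $D \in \Hn$. Also $|\Pd_{d}| \le q^{d}/d$. By (\ref{eq:mean}) and (\ref{eq:conv}), the mean of $\sum_{P \mid D} \kappa(P)$ over $\Hn$ is
\begin{equation}
   \ll \sum_{d \le n} \frac{1}{d} \sum_{m \mid d, \ \ell \nmid m} \phi(m) \ell^{-h(m)/2}
   \ll \log n \sum_{\ell \nmid m} \frac{\phi(m)}{m} \ell^{-h(m)/2}
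   \ll \log n .
   \label{eq:first}
\end{equation}
In the same way, the mean number of pairs $\{P,R\}$ with $\gcd(d_{P},d_{R})=m$ is
\begin{equation}
   \ll \Big( \sum_{d \le n, \ m \mid d} \frac{1}{d} \Big)^{2} \ll \frac{\log^{2} n}{m^{2}} .
   \label{eq:second}
\end{equation}
Therefore the pairs with $\gcd(d_{P},d_{R}) \le X$ contribute $\ll (\log n)^{2} \log X$ to the mean of the second sum in (\ref{eq:ineq}). The choice $X=n$ includes all pairs, and together with (\ref{eq:first}) this gives (\ref{eq:main}).

For general $X$, summing (\ref{eq:second}) over $m>X$ shows that only a proportion $\ll X^{-1}\log^{2} n$ of the $D$ have a pair with $\gcd(d_{P},d_{R})>X$. The sum of $\M(D)$ over the remaining $D$ is $\ll |\Hn| (\log n)^{2} \log X$. Markov's inequality now gives (\ref{eq:tail}), which completes the proof. \\

The congruence modulo $\lambda$ would not have been enough here. In the quadratic case it shows that the zeros associated with prime factors of odd degree are mostly simple, but these account on average for only half of the zeros. A prime factor of even degree produces nothing but multiple zeros modulo $2$. The quantity $\kappa(P)$ controls how many of these the congruence modulo $4$ fails to separate. The method gives no information on whether the zeros are well spaced on the circle.

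\section{Lemmas}

We use Weil's bound in the following form.

\begin{lemma}
Let $\Psi$ be a multiplicative character of $\F_{q^{d}}$ of order $\ell$, with $\Psi(0)=0$. Let $F \in \F_{q^{d}}[x]$ be monic and not an $\ell$-th power, and suppose that $F$ has $r$ distinct roots in an algebraic closure. Then
\[
   \Big| \sum_{x \in \F_{q^{d}}} \Psi(F(x)) \Big| \le (r-1) q^{d/2} .
\]
\end{lemma}
\pr See Theorem 5.41 of \cite{LN}. \\

It is convenient to work with
\[
   G_{D}(u) = (1-qu) L(u,\chi_{D}) \in \mathbb{Z}[\omega][u] .
\]
This has degree at most $n$, because $\chi_{D}$ is a non-trivial character modulo $D$. Our next lemma determines it modulo $\lambda^{2}$. The product of $\lambda$ and an element of $\F_{\ell}[u]$ is well defined to this modulus.

\begin{lemma}
Let $D \in \Hn$. There are $c_{P} \in \F_{\ell}$, depending on $P$ and $D$, such that
\begin{equation}
   G_{D}(u) \equiv \prod_{P \mid D} (1-u^{d_{P}})
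   + \lambda \sum_{P \mid D} \big( S_{P}(u)+c_{P}u^{d_{P}} \big)
     \prod_{\substack{R \mid D \\ R \ne P}} (1-u^{d_{R}})
   \pmod{\lambda^{2}} .
   \label{eq:cong}
\end{equation}
\end{lemma}
\pr For $P \nmid f$ write $[f,P] = \ind \mathrm{N}(f(\alpha))$, where $\alpha$ is a root of $P$. Then $[f_{1}f_{2},P]=[f_{1},P]+[f_{2},P]$. If $Q \nmid D$, then (\ref{eq:chi}) and (\ref{eq:ind}) give $\chi_{D}(Q) \equiv 1+\lambda \varepsilon(Q)$ modulo $\lambda^{2}$, where $\varepsilon(Q)=\sum_{P \mid D} [Q,P]$. Hence, as formal power series,
\[
   \big( 1-\chi_{D}(Q)u^{d_{Q}} \big)^{-1}
   \equiv (1-u^{d_{Q}})^{-1}
   \Big( 1+\lambda \varepsilon(Q) \frac{u^{d_{Q}}}{1-u^{d_{Q}}} \Big)
   \pmod{\lambda^{2}} .
\]
The product of $(1-u^{d_{Q}})^{-1}$ over all primes is $(1-qu)^{-1}$. Multiplying over $Q \nmid D$ we obtain
\begin{equation}
   G_{D}(u) \equiv \prod_{P \mid D} (1-u^{d_{P}}) \cdot
   \Big( 1+\lambda \sum_{j \ge 1} a_{j}u^{j} \Big) \pmod{\lambda^{2}} ,
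   \label{eq:euler}
\end{equation}
where $a_{j}$ is the sum of $\varepsilon(Q)$ over the primes $Q \nmid D$ with $d_{Q} \mid j$.

Let $\sigma_{j}(P)$ be the sum of $[Q,P]$ over all primes $Q \ne P$ with $d_{Q} \mid j$. Removing the primes $Q$ which divide $D$, we find
\begin{equation}
   a_{j} = \sum_{P \mid D} \sigma_{j}(P)
   - \sum_{\substack{P \mid D \\ d_{P} \mid j}} \ \sum_{\substack{R \mid D \\ R \ne P}} [P,R] .
   \label{eq:aj}
\end{equation}
The product of all primes whose degree divides $j$ is $t^{q^{j}}-t$. If $d_{P} \nmid j$, it follows that $\sigma_{j}(P)=s_{j}(P)$, and this depends only on $j$ modulo $d_{P}$. If $d_{P} \mid j$, then differentiation shows that $(t^{q^{j}}-t)/P(t)$ takes the value $-1/P'(\alpha)$ at $\alpha$. So $\sigma_{j}(P)$ has the same value for all multiples $j$ of $d_{P}$. Put
\[
   c_{P} = \sigma_{d_{P}}(P) - \sum_{R \mid D, \ R \ne P} [P,R] .
\]
Then (\ref{eq:aj}) says that
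\[
   \sum_{j \ge 1} a_{j}u^{j} = \sum_{P \mid D} \frac{S_{P}(u)+c_{P}u^{d_{P}}}{1-u^{d_{P}}} ,
\]
and substitution in (\ref{eq:euler}) proves the lemma. \\

For example, let $q=3$ and let $D$ be the prime $t^{4}+t+2$. Then $L(u,\chi_{D})=(1-u)(1+3u^{2})$, $S_{D}(u)=u^{2}$ and $c_{D}=1$. In agreement with (\ref{eq:cong}),
\[
   G_{D}(u) = 1-4u+6u^{2}-12u^{3}+9u^{4} \equiv 1-u^{4}-2(u^{2}+u^{4}) \pmod{4} .
\]

To pass from a congruence to simple zeros we use a standard extension of Eisenstein's criterion.

\begin{lemma}
Let $K$ be a finite extension of $\mathbb{Q}_{\ell}$ with ring of integers $\mathcal{O}$ and uniformizer $\lambda$. Let $F \in \mathcal{O}[x]$, and suppose that its reduction modulo $\lambda$ vanishes at $0$ to exact order $N \ge 1$. Then $F$ has $N$ zeros of positive valuation, counted with multiplicity. If, for some $k<N/2$, the coefficient of $x^{k}$ in $F$ is not divisible by $\lambda^{2}$, then at least $N-k$ of these zeros are simple.
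\end{lemma}
\pr By Hensel's lemma $F=WU$ in $\mathcal{O}[x]$, where $W$ is monic, $W \equiv x^{N}$ modulo $\lambda$, and $U(0)$ is a unit. The zeros of positive valuation are those of $W$. Write $W=W_{1} \cdots W_{r}$ with the $W_{i}$ monic and irreducible over $K$, repetitions being allowed. Each factor has the form $W_{i}=x^{n_{i}}+\lambda V_{i}$ with $n_{i}=\deg W_{i}$ and $V_{i} \in \mathcal{O}[x]$. Hence
\[
   W \equiv x^{N} + \lambda \sum_{i=1}^{r} x^{N-n_{i}} V_{i} \pmod{\lambda^{2}} .
\]
Let $n_{1}$ be the largest of the $n_{i}$. Then $F$ is divisible by $x^{N-n_{1}}$ modulo $\lambda^{2}$, so the hypothesis gives $n_{1} \ge N-k > N/2$. Thus $W_{1}$ occurs only once in $W$. As $K$ has characteristic zero, the zeros of $W_{1}$ are distinct, and they are simple zeros of $F$. \\

We now apply Lemmas 2 and 3 near each root of unity.

\begin{lemma}
The inequality (\ref{eq:ineq}) holds for every $D \in \Hn$.
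\end{lemma}
\pr Fix an embedding of $\overline{\mathbb{Q}}$ in $\overline{\mathbb{Q}}_{\ell}$. It suffices to bound the number of multiple zeros of $G_{D}$ in $\overline{\mathbb{Q}}_{\ell}$, counted with multiplicity. By (\ref{eq:cong}), the reduction of $G_{D}$ modulo $\lambda$ is $\prod_{P \mid D}(1-u^{d_{P}})$. So $G_{D}$ has degree $n$, and its leading and constant coefficients are units. Every zero is therefore congruent to exactly one root of unity $\zeta$ of order prime to $\ell$.

Fix such a $\zeta$. For $P \mid D$ let $N_{P}$ be the order of vanishing of $1-u^{d_{P}}$ at $\zeta$ modulo $\lambda$. Thus $N_{P}$ is the largest power of $\ell$ dividing $d_{P}$ if $\zeta^{d_{P}}=1$, and $N_{P}=0$ otherwise. Choose $P$ with $N_{P}$ maximal. We may suppose that $N_{P} \ge 1$. Put $d=d_{P}$ and
\[
   B_{\zeta} = \sum_{R \mid D, \ R \ne P} N_{R} .
\]
There are $N=N_{P}+B_{\zeta}$ zeros congruent to $\zeta$. Let $\M_{\zeta}$ be the number of them which are multiple. If $\ell \mid d$, let $\nu_{\zeta}$ be the order of vanishing of $\gcd(S_{P}+c_{P},u^{d}-1)$ at the reduction of $\zeta$. If $\ell \nmid d$, let $\nu_{\zeta}=0$. We claim that
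\begin{equation}
   \M_{\zeta} \le 2\nu_{\zeta}+3B_{\zeta} .
   \label{eq:local}
\end{equation}

If $\ell \nmid d$, then $N=1+B_{\zeta}$. Either $B_{\zeta}=0$ and $\M_{\zeta}=0$, or $\M_{\zeta} \le N \le 2B_{\zeta}$. If $\ell \mid d$ and $\nu_{\zeta}+B_{\zeta} \ge N_{P}/2$, then $\M_{\zeta} \le N \le 2\nu_{\zeta}+3B_{\zeta}$. It remains to treat the case
\[
   \ell \mid d , \qquad k := \nu_{\zeta}+B_{\zeta} < N_{P}/2 .
\]

We work in $K=\mathbb{Q}_{\ell}(\omega,\zeta)$. This field is unramified over $\mathbb{Q}_{\ell}(\omega)$, so $\lambda$ is a uniformizer. Put $u=\zeta+x$. Since $\zeta^{d}=1$,
\[
   1-u^{d} = -\sum_{i \ge 1} \binom{d}{i} \zeta^{-i} x^{i} ,
   \qquad \binom{d}{i} = \frac{d}{i} \binom{d-1}{i-1} .
\]
For $1 \le i < N_{P}/2$, the number $d/i$ is divisible in $\mathbb{Z}_{\ell}$ by $\ell$ if $\ell$ is odd, and by $4$ if $\ell=2$. In both cases it is divisible by $\lambda^{2}$. Hence $1-u^{d}$ lies in the ideal $(\lambda^{2},x^{k+1})$. All terms but one on the right of (\ref{eq:cong}) contain the factor $1-u^{d}$, and so
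\[
   G_{D}(\zeta+x) \equiv \lambda \big( S_{P}(u)+c_{P} \big)
   \prod_{R \mid D, \ R \ne P} (1-u^{d_{R}}) \pmod{(\lambda^{2},x^{k+1})} .
\]
As $\nu_{\zeta}<N_{P}$, the polynomial $S_{P}+c_{P}$ vanishes at the reduction of $\zeta$ to exact order $\nu_{\zeta}$. Modulo $\lambda$, the product over $R$ vanishes there to exact order $B_{\zeta}$. Therefore the coefficient of $x^{k}$ in $G_{D}(\zeta+x)$ is not divisible by $\lambda^{2}$. Since $k<N/2$, Lemma 3 gives $\M_{\zeta} \le k$. This proves (\ref{eq:local}).

Finally we sum over $\zeta$. By (\ref{eq:kappa}), those $\zeta$ for which a given $P$ was chosen contribute at most $\kappa(P)$ to $\sum_{\zeta} \nu_{\zeta}$. The choice of $P$ also gives
\[
   B_{\zeta} \le \sum_{\{Q,R\}} \min(N_{Q},N_{R}) .
\]
For each pair, the sum of $\min(N_{Q},N_{R})$ over $\zeta$ is the degree of $\gcd(u^{d_{Q}}-1,u^{d_{R}}-1)$ in $\F_{\ell}[u]$, which is $\gcd(d_{Q},d_{R})$. This gives (\ref{eq:ineq}). \\

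It remains to show that $S_{P}+c$ rarely has a large factor in common with $u^{d}-1$. Suppose that $\ell \mid d$. We have
\[
   \alpha^{q^{d-j}}-\alpha = -(\alpha^{q^{j}}-\alpha)^{q^{d-j}}
\]
and $\ind \mathrm{N}(-1) = d \ind(-1) = 0$. Hence
\begin{equation}
   s_{d-j}(P) = s_{j}(P) \qquad (0<j<d) ,
   \label{eq:sym}
\end{equation}
and only the indices $j \le d/2$ matter. Lemma 1 gives cancellation in sums involving $s_{j}(P)$ as soon as $j$ is a little smaller than $d/2$. In the next lemma we remove the remaining indices by linear algebra.

\begin{lemma}
Let $\ell \mid d$ and let $w \in \F_{\ell}[u]$ be a divisor of $u^{d}-1$ of degree $k \ge 1$. The proportion of $P \in \Pd_{d}$ such that $w$ divides $S_{P}+c$ for some $c \in \F_{\ell}$ is $\ll \ell^{-k/4}$.
\end{lemma}
\pr We work in the $\F_{\ell}$-vector space $\F_{\ell}[u]/(w)$, in which $u^{d}=1$. Put $\eta_{j}=u^{j}+u^{-j}$. By (\ref{eq:sym}),
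\begin{equation}
   S_{P} = \sum_{1 \le j < d/2} s_{j}(P) \eta_{j} + s_{d/2}(P) u^{d/2} ,
   \label{eq:fold}
\end{equation}
where the last term is omitted if $d$ is odd. Let $a=\lceil k/2 \rceil$, so that $2a-2<k \le d$. The elements $1,\eta_{1},\ldots,\eta_{a-1}$ are linearly independent. Indeed, a non-trivial relation between them, multiplied by $u^{a-1}$, would give a non-zero multiple of $w$ of degree at most $2a-2$.

Let $b=\lfloor a/2 \rfloor$, and note that $b<d/2$. Let $U$ be the span of $1$, of the $\eta_{j}$ with $d/2-b \le j<d/2$, and of $u^{d/2}$ if $d$ is even. Let $V$ be the span of $U$ and of all the $\eta_{j}$ with $1 \le j<d/2$. Then $S_{P} \in V$ and
\begin{equation}
   \dim V/U \ge a-b-2 .
   \label{eq:dim}
\end{equation}
If $w$ divides $S_{P}+c$, then $S_{P} \in U$. By orthogonality, the proportion of $P$ with $S_{P} \in U$ equals
\begin{equation}
   \frac{1}{|V/U|} \sum_{\theta} E(\theta) , \qquad
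   E(\theta) = \frac{1}{|\Pd_{d}|} \sum_{P \in \Pd_{d}} e \Big( \frac{\theta(S_{P})}{\ell} \Big) ,
   \label{eq:orth}
\end{equation}
where $\theta$ runs over the linear forms on $V$ which vanish on $U$.

Suppose that $\theta \ne 0$. Represent $\theta(\eta_{j})$ by $e_{j} \in \{0,\ldots,\ell-1\}$ and put
\[
   F(x) = \prod_{1 \le j < d/2-b} (x^{q^{j}}-x)^{e_{j}} .
\]
The exponents in this product are not all zero. If $j$ is the largest index with $e_{j} \ne 0$, then any element of exact degree $j$ over $\F_{q}$ is a root of $F$ of multiplicity $e_{j}$. Thus $F$ is not an $\ell$-th power. The number of its distinct roots is at most
\[
   \sum_{1 \le j<d/2-b} q^{j} \le \tfrac{3}{2} q^{d/2-b} .
\]
The character $\Psi(x)=e(\ind \mathrm{N}(x)/\ell)$ of $\F_{q^{d}}^{\times}$ has order $\ell$. By (\ref{eq:spin}) and (\ref{eq:fold}), we have $e(\theta(S_{P})/\ell)=\Psi(F(\alpha))$ for each root $\alpha$ of $P$. So $E(\theta)$ is the mean of $\Psi(F(\alpha))$ over the elements $\alpha$ of exact degree $d$. The number of other elements of $\F_{q^{d}}$ is at most $\frac{3}{2}q^{d/2}$, and this is at most $\frac{1}{2}q^{d}$ because $q \ge 3$ and $d \ge 2$. Lemma 1 now gives
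\[
   |E(\theta)| \le \frac{2}{q^{d}} \Big( \tfrac{3}{2} q^{d-b} + \tfrac{3}{2} q^{d/2} \Big)
   \le 6q^{-b} \le 6\ell^{-b} .
\]
Since $E(0)=1$, it follows from (\ref{eq:dim}) that the proportion (\ref{eq:orth}) is at most
\[
   \ell^{b+2-a}+6\ell^{-b} \ll \ell^{-a/2} \le \ell^{-k/4} ,
\]
as required.

\subsection{Proof of Corollary 1}

\pr The inequality (\ref{eq:ineq}) is Lemma 4. In proving (\ref{eq:mean}) we may assume that $\ell \mid d$.

Partition the distinct roots of $u^{d}-1$ in $\overline{\F}_{\ell}$ into orbits under the maps $\zeta \mapsto \zeta^{\ell}$ and $\zeta \mapsto \zeta^{-1}$. Each orbit is the set of roots of a monic squarefree polynomial in $\F_{\ell}[u]$. Let $\mathcal{W}$ be the set of these polynomials. By (\ref{eq:sym}), $S_{P}+c$ is fixed by the automorphism $u \mapsto u^{-1}$ of $\F_{\ell}[u]/(u^{d}-1)$. Hence $\gcd(S_{P}+c,u^{d}-1)$ vanishes to the same order at all points of an orbit, and so it is a product of powers of members of $\mathcal{W}$. Consequently
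\[
   \kappa(P) \le \sum_{w \in \mathcal{W}} \deg w \cdot
   \# \{ i \ge 1 : \ w^{i} \mid u^{d}-1 , \ \ w^{i} \mid S_{P}+c \ \mbox{for some} \ c \} .
\]
We average over $P$ and apply Lemma 5 to each $w^{i}$. This yields
\begin{equation}
   \frac{1}{|\Pd_{d}|} \sum_{P \in \Pd_{d}} \kappa(P)
   \ll \sum_{w \in \mathcal{W}} \deg w \sum_{i \ge 1} \ell^{-i (\deg w)/4}
   \ll \sum_{w \in \mathcal{W}} (\deg w) \, \ell^{-(\deg w)/4} .
   \label{eq:orbits}
\end{equation}
The roots of a given $w$ have a common order $m$, with $m \mid d$ and $\ell \nmid m$. If $m \ge 3$, the subgroup of $(\mathbb{Z}/m\mathbb{Z})^{\times}$ generated by $\ell$ and $-1$ has order $2h(m)$, so that $\deg w=2h(m)$. The degrees of the $w$ belonging to this $m$ add up to $\phi(m)$. These $w$ therefore contribute $\phi(m)\ell^{-h(m)/2}$ to the last sum in (\ref{eq:orbits}). The orders $m \le 2$ contribute $O(1)$, which is absorbed by the term $m=1$ of (\ref{eq:mean}). This proves (\ref{eq:mean}).

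\subsection{Proof of Theorem 2}

\pr When $D=P$ is prime, the second sum in (\ref{eq:ineq}) is empty and $\M(P) \le 2\kappa(P)$. By (\ref{eq:mean}),
\begin{equation}
   A(n) \ll \sum_{m \mid n, \ \ell \nmid m} \phi(m) \ell^{-h(m)/2} .
   \label{eq:an}
\end{equation}
Since $m \le \ell^{h(m)}+1$, the right side is $\ll \sum_{m \mid n} m^{1/2} \ll_{\epsilon} n^{\frac{1}{2}+\epsilon}$. This is the first assertion. For the second, we sum (\ref{eq:an}) over $n \le N$ and use (\ref{eq:conv}) to obtain
\[
   \sum_{n \le N} A(n) \ll N \sum_{\ell \nmid m} \frac{\phi(m)}{m} \ell^{-h(m)/2} \ll N .
\]

\end{document}
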